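\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bP}{\overline P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title[Guillemin boundary conditions on arbitrary polytopes]{The Monge-Amp\`ere Equation with Guillemin Boundary Conditions on Arbitrary Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Guillemin boundary problem for the Monge-Amp\`ere equation is solved on every convex polytope, simple or not, in every dimension, for Dini continuous densities. The Dini condition is optimal. At simple boundary points we prove sharp Schauder regularity of all orders, and real analyticity.
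\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a singular Monge-Amp\`ere equation on a polytope, for which only the values at the vertices are prescribed. Let $l_1,\dots,l_N$ be affine functions on $\R^n$ such that $P=\bigcap\{l_i>0\}$ is nonempty and bounded, and put
\[
n_i=\nabla l_i,\qquad G=\sum_{i=1}^N l_i\log l_i .
\]
Given a positive function $H\in C^0(\bP)$, we look for a convex function $u$ on $\bP$ with
\begin{gather}
\det D^2u=H\det D^2G\quad\text{in }P,\label{eq}\\
v:=u-G\ \text{ Lipschitz on }\bP.\label{bc}
\end{gather}
The equation is meant in the sense of Alexandrov. Redundant inequalities $l_i>0$ are allowed. Discarding constant $l_i$ and adding up proportional ones changes $G$ by an affine function, so we assume that there are none of either kind. A point $z\in\bP$ is \emph{simple} if the vectors $n_i$ with $l_i(z)=0$ are linearly independent. We call $P$ simple if all its points are.

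The problem was introduced by Rubin \cite{R}, with right-hand side $1/(h\,l_1\cdots l_N)$ and with $v\in C^\infty(\bP)$. By the Cauchy--Binet formula,
\[
l_1\cdots l_N\det D^2G=\sum_{|I|=n}\det(n_i:i\in I)^2\prod_{j\notin I}l_j ,
\]
and this polynomial is positive on $\bP$ exactly when $P$ is simple. In that case the two forms of the equation are equivalent, and Rubin's compatibility condition on $h$ says that $H=1$ at the vertices.

For polygons and smooth data, Rubin proved existence, and smoothness of $v$ away from the vertices. Huang \cite{H} proved smoothness at the vertices. Huang and Shen \cite{HS} extended this to simple polytopes of any dimension, again for smooth data. They also showed that Rubin's form of the problem has no solution unless $P$ is simple. For $H\in C^\alpha$ and $n=2$, Bayrami, Seyyedali and Talebi \cite{BST} proved, among other estimates, that $D^2u$ is comparable to $D^2G$ and that $v\in C^{1,\alpha}$. They left $n\ge3$ open.

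In the form \eqref{eq}--\eqref{bc}, the problem requires no hypothesis on the polytope. By a modulus we mean a continuous concave increasing function $\omega$ with $\omega(0)=0$. It is Dini if $\int_0^1\omega(t)\,dt/t<\infty$.

\begin{theo}\label{main}
Let $P\subset\R^n$ be any convex polytope, $n\geq1$.

{\rm(a)} If \eqref{eq}--\eqref{bc} has a solution, then $H=1$ at every vertex.

{\rm(b)} Conversely, suppose that $H=1$ at every vertex and that $H$ has a Dini modulus of continuity $\omega$. For each choice of values at the vertices, \eqref{eq}--\eqref{bc} has exactly one solution $u$ taking these values. It belongs to $C^2(P)$, its restriction to each face solves the same problem on that face, and
\begin{equation}\label{hess}
|\nabla v|\le C,\qquad C^{-1}D^2G\le D^2u\le C\,D^2G\quad\text{in }P.
\end{equation}
Here $C$ depends only on the $l_i$, $\min H$, $\omega$ and the vertex values.

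{\rm(c)} Part {\rm(b)} is sharp in two respects. For every modulus $\omega$ that is not Dini, there is a positive $H$ with modulus $\omega$, equal to $1$ at the vertices, for which no solution exists. If a vertex $p$ lies on more than $n$ edges, then the function $v$ of {\rm(b)} is not differentiable at $p$ unless the vertex values lie in a certain affine hyperplane.
\end{theo}

At simple points much more is true. In \S5 we recall the H\"older spaces $C^{m,\alpha}_*$ and $C_*^{m,2+\alpha}$, in which distances and the last two derivatives are measured in the Riemannian metric $D^2G$. They satisfy $C^{m,\alpha}\subset C^{m,\alpha}_*$ and $C_*^{m,2+\alpha}\subset C^{m+1,\alpha/2}$.

\begin{theo}\label{reg}
Let $u$ be as in Theorem \ref{main}{\rm(b)}, let $z\in\bP$ be simple, and let $0<\alpha<1$. The following hold in a neighborhood of $z$ in $\bP$.

{\rm(a)} If $H\in C^\alpha$, then $v\in C^{1,\alpha}$.

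{\rm(b)} If $H\in C^{m,\alpha}_*$ with $m\ge0$, then $v\in C_*^{m,2+\alpha}$. In particular $v$ is smooth if $H$ is.

{\rm(c)} If $H$ is real analytic, then so is $v$.
\end{theo}

The exponent in (a) is optimal already for $n=1$, and for $m=0$ the converse of (b) is immediate from the equation. For simple $P$, the smooth case of (b) is the theorem of \cite{H,HS}, which we do not use. We do not study expansions of $v$ at non-simple points beyond \eqref{hess}.

\medskip
Here are the main steps. As in \cite{R,HS}, induction on the dimension turns the problem into a Dirichlet problem. The new ingredient is the estimate
\[
|v-\bar v|\le C\min_{i\ne j}\sqrt{l_il_j},
\]
where $\bar v$ is a Lipschitz extension of the boundary values of $v$. It has the right scaling at all faces of codimension at least two simultaneously, whatever their combinatorics. Its barrier is a variant of the concave products of the $l_i$ used in \cite{R,HS}. After rescaling, only a single facet remains to be studied, and there an explicit barrier suffices. At a simple corner we subtract from $v$ its restrictions to the faces, and estimate the remainder by a compactness iteration in the manner of Caffarelli \cite{C0}. The first step of this uses a Liouville theorem similar to one in \cite{HS}.

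\medskip
The origin of the problem is toric geometry. Invariant K\"ahler metrics on a toric manifold correspond to convex functions $u$ on the moment polytope with $u-G$ smooth \cite{G,A}. Abreu's scalar curvature equation splits into a Monge-Amp\`ere equation of the form \eqref{eq} and a linearized Monge-Amp\`ere equation; see \cite{D,R}. Non-simple polytopes correspond to toric varieties with worse than orbifold singularities, where $G$ is still the natural potential \cite{BGL}.

\medskip
Section 2 contains the necessary condition, uniqueness, and the construction of the boundary values. Section 3 solves the Dirichlet problem, and Section 4 completes the proof of Theorem \ref{main}. Sections 5 and 6 prove Theorem \ref{reg}.

\section{Consequences of the boundary condition}

Faces are closed and nonempty. For a face $F$, let $I(F)=\{i: l_i=0\text{ on }F\}$ and $G_F=G|_F$. The relative interior of $F$ is the polytope defined in its affine hull by the $l_i$ with $i\notin I(F)$, and $G_F$ is its potential. This gives meaning to the problem on $F$.

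We use the standard facts on Alexandrov solutions from \cite[Chapter 1]{Gu}: the comparison principle, weak continuity of the Monge-Amp\`ere measure, and the viscosity property. The last says the following for $\det D^2u=f$, with $f$ continuous and $\phi\in C^2$. At a local maximum of $u-\phi$ we have $D^2\phi\ge0$ and $\det D^2\phi\ge f$. At a local minimum where $D^2\phi>0$ we have $\det D^2\phi\le f$.

The function $G$ has inward derivative $-\infty$ at every boundary point. Therefore, if $w$ is Lipschitz on $\bP$ and $\ep>0$,
\begin{equation}\label{inside}
\max_{\bP}(w-\ep G)\ \text{ and }\ \min_{\bP}(w+\ep G)\ \text{ are attained only in }P.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $p$ be a vertex and $\sigma=\sum_{i\in I(p)}l_i$. In $\bP$, this affine function vanishes only at $p$. By \eqref{inside}, $u-(1+\ep)G-K\sigma$ has its maximum at a point $x_K\in P$, and so $H(x_K)\le(1+\ep)^n$. As $K\to\infty$ we have $x_K\to p$. Hence $H(p)\le1$. The minimum of $u-(1-\ep)G+K\sigma$ gives $H(p)\ge1$ in the same way.
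\end{proof}

\begin{lem}\label{comp}
Let $u,\tilde u$ solve \eqref{eq}--\eqref{bc} with positive continuous densities $H,\tilde H$. Suppose that $u\in C^2(P)$ satisfies \eqref{hess}. If $\tilde H\ge H$ and $\tilde u\le u$ at the vertices, then $\tilde u\le u$ in $\bP$. The same holds with these three inequalities reversed.
\end{lem}

\begin{proof}
Fix $\eta>0$ and let $\phi=u+\ep G-\eta|x|^2/2$. By \eqref{inside}, $\tilde u-\phi$ has its maximum at some $x_\ep\in P$. There $Q=D^2\phi$ is positive and $\det Q\ge\det D^2u$, so
\[
(1+C\ep)^n\det D^2u\ge\det(Q+\eta\,\Id)\ge(1+\eta\tr Q^{-1})\det D^2u.
\]
Since $Q\le CD^2G$, this gives
\begin{equation}\label{trace}
\eta\tr (D^2G(x_\ep))^{-1}\le C\ep.
\end{equation}
Near a point of $\bP$ other than a vertex, $D^2G(e,e)$ is bounded for a unit vector $e$ parallel to the smallest face containing the point. So $\tr(D^2G)^{-1}$ is bounded below there, and $x_\ep$ approaches the set of vertices as $\ep\to0$. Let $\ep\to0$ and then $\eta\to0$.

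For the reverse statement take $\phi=u-\ep G+\eta|x|^2/2$. At the minimum of $\tilde u-\phi$ we have $\det((1-C\ep)D^2u+\eta\,\Id)\le\det D^2u$, which again gives \eqref{trace}.
\end{proof}

Uniqueness in Theorem \ref{main}(b) thus follows from existence with \eqref{hess}, which we prove by induction on $n$. For $n=1$ the equation is
\begin{equation}\label{ode}
v''=(H-1)G''.
\end{equation}
Here $G''$ is comparable to the inverse distance to the endpoints, so the right-hand side is integrable by the Dini condition. This settles $n=1$.

Let $n\ge2$ and solve the problem on every proper face. By uniqueness these solutions agree on intersections, and they define a function $g$ on $\partial P$. The function $g-G$ is continuous, and Lipschitz on each facet, hence Lipschitz on $\partial P$. Fix a Lipschitz extension $\bar v$ to $\bP$. There is $\theta\in(0,1)$ such that, in the relative interior of every proper face $F$ of positive dimension,
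\begin{equation}\label{face}
-\theta D^2G_F\le D^2(\bar v|_F)\le C D^2G_F.
\end{equation}

\section{Solution of the Dirichlet problem}

Let $d(x)\le d_2(x)$ be the two smallest of the numbers $l_i(x)$, and put
\[
\psi=\sqrt{d\,d_2}=\min_{i\neq j}\sqrt{l_il_j}.
\]
Then $d$ is comparable to $\dist(\cdot,\partial P)$, and $D^2G\le Cd^{-1}\Id$. For $a\ge0$ and $s>0$ let $\Phi(a,s)=a\log(a/s)-a+s\geq0$. For a face $F$ and $z$ in its relative interior, set
\[
E_F(x,z)=\sum_{i\notin I(F)}\Phi(l_i(x),l_i(z)),\qquad \sigma_F=\sum_{i\in I(F)}l_i .
\]
On $F$, the function $E_F(\cdot,z)$ is $G_F$ minus its tangent plane at $z$. We write $E=E_{\bP}$.

For proper $F$, the function $\sigma_F$ is comparable to $\dist(\cdot,F)$ on $\bP$. Indeed, when $x$ is written as a convex combination of vertices, those outside $F$ have total weight at most $C\sigma_F(x)$.

We need a projection onto $F$ that changes each $l_i$ only slightly, unless it makes it vanish.

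\begin{lem}\label{proj}
For $0<\ep\le\frac12$ there are $\delta,C>0$ with the following property. If $x\in\bP$ and $\dist(x,F)\le\delta$, there is $\pi\in F$ such that $|x-\pi|\le C\dist(x,F)$ and, for each $i$,
\[
l_i(\pi)=0\qquad\text{or}\qquad|l_i(\pi)-l_i(x)|\le\ep\,l_i(x).
\]
\end{lem}

\begin{proof}
Try the point $\pi$ of $F$ nearest to $x$. If the alternative fails for some $i$, then $0<l_i(\pi)\le C_\ep|x-\pi|$. For small $\delta$ this forces $l_i$ to vanish at some vertex of $F$. Thus $F_1=F\cap\{l_i=0\}$ is a smaller face. By the remark before the lemma, applied in $F$, we have $\dist(\pi,F_1)\le Cl_i(\pi)$. Hence $\dist(x,F_1)\le C_\ep\dist(x,F)$. Replace $F$ by $F_1$ and repeat. The process stops after at most $n$ steps.
\end{proof}

\begin{lem}\label{sandwich}
Let $w$ be Lipschitz on $\bP$, with $w=\bar v$ on $\partial P$. There are $\kappa,C>0$ such that for each $x_0\in\bP$ there exist $W^\pm\in C^0(\bP)\cap C^\infty(P)$ with
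\[
W^-\le G+w\le W^+,\qquad \kappa D^2G\le D^2W^\pm\le CD^2G,
\]
and $W^+(x_0)-W^-(x_0)\le Cd(x_0)$.
\end{lem}

\begin{proof}
Choose $\eta\in(0,1)$ with $\kappa:=1-\theta(1+\eta)>0$, and let $\ep=\eta/2$. We claim that
\begin{equation}\label{scalar}
\Phi(a',s)\le(1+\eta)\Phi(a,s)+C|a'-a|\quad\text{if }a'=0\text{ or }|a'-a|\le\ep a.
\end{equation}
By homogeneity take $s=1$. As $a\to0$ or $a\to\infty$, the ratio $\Phi(a',1)/\Phi(a,1)$ is at most $1+\ep+o(1)$. For $a$ in a compact subset of $(0,\infty)$, the last term of \eqref{scalar} suffices.

Let $z$ lie in the relative interior of a proper face $F$. Let $\ell$ be an affine function with $|\nabla\ell|\le C$ whose restriction to $F$ is tangent to $\bar v|_F$ at $z$. We show that on $\bP$
\begin{equation}\label{two}
-(1-\kappa)E_F(\cdot,z)-C\sigma_F\le w-\ell\le CE_F(\cdot,z)+C\sigma_F.
\end{equation}
This is trivial where $\dist(x,F)>\delta$, since $w-\ell$ is bounded. Otherwise take $\pi$ from Lemma \ref{proj}. By \eqref{face},
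\[
-\theta E_F(\pi,z)\le(w-\ell)(\pi)\le CE_F(\pi,z).
\]
By \eqref{scalar}, $E_F(\pi,z)\le(1+\eta)E_F(x,z)+C\sigma_F(x)$. Since $w-\ell$ is Lipschitz and $|x-\pi|\le C\sigma_F(x)$, \eqref{two} follows.

Define $W^-$ and $W^+$ by adding $G+\ell$ to the left and right members of \eqref{two}. They have the required Hessians, and it remains to choose $z$. If $x_0$ is close to $\partial P$, let $z$ be its projection from Lemma \ref{proj} onto the nearest facet. Let $F$ be the smallest face containing $z$. For $i\notin I(F)$ the numbers $l_i(x_0)$ and $l_i(z)$ are within a factor $2$, so
\[
E_F(x_0,z)+\sigma_F(x_0)\le C|x_0-z|\le Cd(x_0).
\]
If $x_0$ is not close to $\partial P$, let $z$ be any vertex.
\end{proof}

\begin{prop}\label{dir}
There is a convex solution $u\in C^0(\bP)$ of \eqref{eq} with $u=g$ on $\partial P$, and $v=u-G$ satisfies
\begin{equation}\label{key}
|v-\bar v|\le C\psi.
\end{equation}
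\end{prop}

\begin{proof}
\emph{Upper bound.} Let $u$ be any convex function on $\bP$ with $u\le g$ on $\partial P$. Let $x\in P$, with $l_i(x)=d$ and $l_j(x)=d_2$. Choose a bounded vector $e$ with $n_i\cdot e=-1$, and also $n_j\cdot e=1$ if $n_i,n_j$ are independent. If they are parallel, a linear combination of $l_i,l_j$ is a nonzero constant, so $d_2\ge c$. In both cases the line through $x$ in direction $e$ meets $\partial P$ at $z_1=x+t_1e$ and $z_2=x-t_2e$, with $0<t_1\le d$ and $0<t_2\le Cd_2$.

Write $x=\lambda_1z_1+\lambda_2z_2$ with $\lambda_1+\lambda_2=1$. Then $\lambda_1t_1=\lambda_2t_2\le d$. Since $\Phi(a,s)\le Cs^{-1/2}|a-s|^{3/2}$, convexity gives
\begin{align*}
(u-G-\bar v)(x)&\le\sum_{b=1,2}\lambda_b\big(\bar v(z_b)-\bar v(x)+E(z_b,x)\big)\\
&\le C\sum_{b=1,2}\lambda_b\big(t_b+d^{-1/2}t_b^{3/2}\big)\le C\psi(x).
\end{align*}

\emph{Subsolutions.} Take $W^-$ from Lemma \ref{sandwich} with $w=\bar v$. The function $W^--K\psi$ is convex, and at most $g$ on $\partial P$. Near almost every point, $\psi=\sqrt{l_il_j}$ for a single pair with $l_i=d$, $l_j=d_2$. There
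\[
-D^2\psi=\tfrac14\psi\,\xi\otimes\xi,\qquad \xi=\frac{n_i}{l_i}-\frac{n_j}{l_j}.
\]
We have $|\xi|\ge c/d$. This is clear if $n_i,n_j$ are independent. If they are parallel, $l_il_j\xi$ is a nonzero constant vector. Using $(D^2G)^{-1}\ge cd\,\Id$ and $\psi\ge d$, we get
\[
\det D^2(W^--K\psi)\ge\kappa^n\Big(1+\frac{K\psi}{4\kappa}\,\xi\cdot(D^2G)^{-1}\xi\Big)\det D^2G\ge\kappa^n(1+cK)\det D^2G.
\]
Fix $K$ so that $\kappa^n(1+cK)\ge\max H$. The Monge-Amp\`ere measure of $W^--K\psi$ then dominates $\mu=H\det D^2G\,dx$.

\emph{Existence.} Let $\underline u$ be the supremum of these subsolutions over $x_0\in\bP$. It is convex, it equals $g$ on $\partial P$, and $\underline u\ge G+\bar v-C\psi$. By the upper bound it is continuous on $\bP$.

Hartenstine \cite{Ha} proved that the Dirichlet problem on a bounded convex domain is solvable for every finite measure, provided the boundary data have a continuous convex extension. Let $u_j$ be the solution with data $g$ and with measure $\mu$ restricted to $\{d>1/j\}$. By comparison the $u_j$ decrease and stay above $\underline u$. Their limit solves \eqref{eq} and satisfies \eqref{key}, so it is continuous on $\bP$.
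\end{proof}

\section{Behavior near a facet and the Hessian estimate}

Estimate \eqref{key} gives $|v-\bar v|\le Cd$ except where $d\ll d_2$, that is, where only one facet is close. The following lemma treats that region.

\begin{lem}\label{facet}
Let $U(t,y)$ be convex and continuous on $\{0\le t\le r_0,\ |y|\le r_0\}$, where $y\in\R^{n-1}$. Suppose that $\phi=U(0,\cdot)$ is $C^2$, with $\Lambda^{-1}\Id\le D^2\phi\le\Lambda\,\Id$, and that
\[
|U-\phi-t\log t|\le\Lambda\sqrt t,\qquad e^{-\mu(t)}\le\frac{t\det D^2U}{\det D^2\phi}\le e^{\mu(t)},
\]
where $\mu(t)\ge\sqrt t$ is a Dini modulus. Then
\[
|U(t,0)-\phi(0)-t\log t|\le Ct\qquad(0\le t\le r),
\]
with $r$ and $C$ depending only on $n,r_0,\Lambda,\mu$.
\end{lem}

\begin{proof}
The Dini condition lets us solve $t\gamma''=\mu$ with $\gamma(0)=\gamma'(0)=0$. Put
\[
b=-|y|^4+K|y|^2t\log t+K\gamma(t)-K_1t .
\]
Multiply the $t$-row and the $t$-column of each Hessian by $\sqrt t$. The Hessian of $\phi+t\log t$ becomes $M_0=\operatorname{diag}(1,D^2\phi)$. That of $b$ becomes the matrix $S$ with
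\[
S_{tt}=Km,\qquad S_{ty}=2K\sqrt t\,(1+\log t)\,y,\qquad S_{yy}=-D^2|y|^4+2Kt\log t\,\Id,
\]
where $m=|y|^2+\mu(t)$. For fixed $K$, as $(t,y)\to0$, both $t\log t$ and $|S|^2$ are $o(m)$. Hence
\[
\pm\big(\log\det(M_0\pm S)-\log\det M_0\big)=\tr(M_0^{-1}S)+o(m)\ge(K-C)m-o(m),
\]
with $C$ independent of $K$. Take $K=C+2$. On a small cylinder $\{t\le r,\ |y|\le r\}$ the right-hand side is at least $\mu(t)$. There $\phi+t\log t+b$ is a convex subsolution and $\phi+t\log t-b$ is a convex supersolution.

On this cylinder $b\le-|y|^4-(K_1-C)t$. For large $K_1$ this gives $b\le-\Lambda\sqrt t$ on its whole boundary. The comparison principle yields $|U-\phi-t\log t|\le-b$ inside. Now set $y=0$.
\end{proof}

\begin{prop}\label{lip}
The function $v$ is Lipschitz on $\bP$.
\end{prop}

\begin{proof}
We first prove $|v-\bar v|\le Cd$. By \eqref{key} we need only consider points $x$ with $l_1(x)=d<\delta d_2$, for a small fixed $\delta$. Let $\nu=n_1/|n_1|^2$ and $z=x-d\nu$. Then $\rho=\min_{j\ne1}l_j(z)$ is comparable to $d_2$, and $z$ lies in the relative interior of the facet $F=\bP\cap\{l_1=0\}$.

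Use the coordinates $(t,y)\mapsto z+\rho t\nu+Ty$, where $T$ maps $\R^{n-1}$ onto the tangent space of $F$ and $T^tD^2G_F(z)T=\rho\,\Id$. For $j\ne1$, the gradient of $l_j$ in these coordinates is at most $C\sqrt{\rho\,l_j(z)}\le Cl_j(z)$. So on a cylinder of fixed size $r_0$, each of these $l_j$ is within a factor $2$ of $l_j(z)$. It follows that, up to an affine function,
\[
G/\rho=t\log t+\Gamma(t,y),\qquad\|\Gamma\|_{C^3}\le C,\qquad C^{-1}\Id\le D^2_y\Gamma(0,y)\le C\,\Id .
\]
Let $U=t\log t+\Gamma+v/\rho$ and $\phi=U(0,\cdot)$. The equations in $P$ and on $F$ read
\[
t\det D^2U=H\,\big(\det D^2_y\Gamma+t\det D^2\Gamma\big),\qquad \det D^2\phi=\big(H\det D_y^2\Gamma\big)\big|_{t=0}.
\]
By \eqref{face}, $D^2\phi$ is comparable to $\Id$. On the cylinder $\psi\le C\rho\sqrt t$, so \eqref{key} gives $|U-\phi-t\log t|\le C\sqrt t$. Lemma \ref{facet} therefore applies with $\mu(t)=C(\omega(Ct)+\sqrt t)$. At $t=d/\rho$ it gives $|v(x)-v(z)|\le Cd$, as required.

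Now let $p$ be a subgradient of $u$ at $x\in P$, let $|e|=1$, and let $s=c\,d(x)$ with $c$ small. The bound just proved, with $D^2G\le Cd^{-1}\Id$, gives
\[
s\,p\cdot e\le u(x+se)-u(x)\le s\nabla G(x)\cdot e+Cs.
\]
Hence $|p-\nabla G(x)|\le C$.
\end{proof}

We use the interior estimates of Caffarelli \cite{C1,C2} and Jian--Wang \cite{JW} in the following form. Let $S$ be a convex domain lying between two fixed balls about $0$. Let $U$ be convex and constant on $\partial S$, with $\det D^2U=f$, where $f$ lies between two positive constants and has a given Dini modulus. Then on a smaller ball $U$ is $C^2$, and $D^2U$ has a bound and a modulus of continuity depending only on these data. If $f$ is bounded in $C^\alpha$ near $0$, so is $D^2U$ on a smaller ball.

\begin{prop}\label{whitney}
Let $x_0\in P$ and $d=d(x_0)$, and choose $T$ with $T^tD^2G(x_0)T=d\,\Id$. Let $\ell$ be a supporting plane of $u$ at $x_0$. For a fixed $\tau>0$, the function $U(\xi)=(u-\ell)(x_0+T\xi)/d$ satisfies the above hypotheses on $S=\{U<\tau\}$, uniformly in $x_0$.
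\end{prop}

\begin{proof}
Write $s_i=l_i(x_0)\ge d$, $E=E(\cdot,x_0)$ and $x=x_0+T\xi$. Then
\[
d\,|\xi|^2=\sum_i(l_i(x)-s_i)^2/s_i.
\]
The ball $|\xi|\le\frac12$ lies in $P$, and $E\le Cd$ on it. Apply the inequality $\lambda(a-s)\le\Phi(a,s)+s(e^\lambda-1-\lambda)$ with $\lambda=\pm\eta^{-1}\sqrt{d/s_i}$. This gives
\begin{equation}\label{young}
d\,|\xi|\le\eta E+C_\eta d\quad\text{on }\bP,\ \text{ for every }\eta>0.
\end{equation}

Apply Lemma \ref{sandwich} with $w=v$, and let $\ell^\pm$ be the tangent planes of $W^\pm$ at $x_0$. Then $\ell^-+\kappa E\le u\le\ell^++CE$. The affine functions $\ell^+-\ell$ and $\ell^+-\ell^-$ are at least $-Cd$ on $|\xi|\le\frac12$, and at most $Cd$ at $\xi=0$. So they are bounded by $Cd(1+|\xi|)$, and \eqref{young} yields
\[
\tfrac\kappa2E-Cd\le u-\ell\le CE+Cd .
\]
By convexity $S$ contains the ball $|\xi|\le c\tau$. On $\{u-\ell<d\}$ we have $E\le Cd$, hence $|\xi|\le C$ and $l_i\le Cs_i$.

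Next we keep $S$ away from $\partial P$. Fix $o\in P$. Suppose that $x\in\bP$ has $(u-\ell)(x)<d$ and $d(x)\le\tau d$, and put $x'=x+\tau d\,(o-x)$. By convexity,
\[
E(x')-E(x)\le\tau d\sum_i\big(l_i(o)-l_i(x)\big)\log\frac{l_i(x')}{s_i}.
\]
Each summand is at most $C$. Indeed $l_i(x')\le Cs_i$ for all $i$, and $l_i(x')\ge l_i(o)$ when the first factor is negative. A summand with $l_i(x)\le\tau d$ is at most $C-c\log(1/\tau)$. By Proposition \ref{lip}, $u-\ell-E$ is uniformly Lipschitz. Thus, for a small fixed $\tau$,
\[
0\le(u-\ell)(x')\le(u-\ell)(x)+\tau d\,\big(C-c\log(1/\tau)\big)\le(u-\ell)(x)-\tau d.
\]
So $l_i>\tau d$ on $S$ for all $i$. Together with $|l_i-s_i|\le C\sqrt{d\,s_i}$, this shows that $l_i$ is comparable to $s_i$ on $S$.

Finally,
\[
\det D^2U=H\det\sum_i\frac{T^tn_i\otimes T^tn_i}{d\,l_i},\qquad |T^tn_i|^2\le d\,s_i\le s_i^2 .
\]
The last determinant is comparable to $1$ and has bounded derivatives on $S$. Since $|T|\le C$, the function $H$ has modulus $\omega(Ct)$ in $\xi$.
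\end{proof}

The interior estimates at $\xi=0$ give $u\in C^2(P)$ and \eqref{hess}. This completes the induction and proves Theorem \ref{main}(b).

\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $\rho$ be the distance to the set of vertices, and suppose that $u$ is a solution for $H=1+\omega(\rho)$. The densities $H_j=1+\min(\omega(\rho),j\rho)$ are Lipschitz. Let $u_j$ be the corresponding solutions with the vertex values of $u$. Then $u\le u_j$ by Lemma \ref{comp}. Parametrize an edge by $[0,1]$, solve \eqref{ode} for $u_j-G$, and let $j\to\infty$. This gives
\[
\frac{v(t)-v(0)}t\le v(1)-v(0)-\int_t^1(1-s)(H-1)G''\,ds.
\]
The right-hand side tends to $-\infty$ as $t\to0$, contradicting \eqref{bc}.

For the second statement, let $[p,q]$ be an edge. By \eqref{ode}, the derivative of $v$ at $p$ along $q-p$ equals $v(q)-v(p)$ plus a number independent of the vertex values. If $p$ lies on more than $n$ edges, the vectors $q-p$ satisfy a nontrivial linear relation. Differentiability at $p$ imposes the same relation on these derivatives.
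\end{proof}

\section{Behavior near a simple corner}

Choose affine coordinates in which $z=0$ and the $l_i$ vanishing at $z$ are $x_1,\dots,x_k$. The case $k=0$ is classical interior regularity, so let $k\ge1$. Put $y=(x_{k+1},\dots,x_n)$ and $\Omega=\R_+^k\times\R^{n-k}$. Unless stated otherwise, assertions concern a small neighborhood of $0$ in $\overline\Omega$.

Set $X_j=x_j$ and $r_j=2\sqrt{x_j}$ for $j\le k$. Set $X_j=1$ and $r_j=x_j$ for $j>k$. Then $\partial_{r_j}=\sqrt{X_j}\,\partial_j$. Define
\[
A_{ij}(w)=\sqrt{X_iX_j}\;w_{ij},\qquad M(w)=\operatorname{diag}(\Id_k,0)+A(w).
\]
Thus $A_{ij}=\partial_{r_i}\partial_{r_j}$, except that $A_{ii}=\partial_{r_i}^2-r_i^{-1}\partial_{r_i}$ for $i\le k$.

We write $B_\rho(x)$ for balls in $\overline\Omega$ in the coordinates $r$. If $\rho=\min_{i\le k}r_i(x)>0$, we call $B_{\rho/2}(x)$ a \emph{Whitney ball}. Recall that in a convex domain, a uniform bound for the $C^\alpha$ seminorm on balls of radius proportional to the distance to the boundary implies a global bound. One joins two points by a chain of such balls and sums a geometric series.

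The following spaces are those of \cite{DH,EM}. The space $C^\alpha_*$ consists of the functions that are $\alpha$-H\"older in $r$. A continuous function $w$, of class $C^2$ in $\Omega$, belongs to $C_*^{2+\alpha}$ if each $A_{ij}(w)$ extends to a $C^\alpha_*$ function that vanishes on $\{x_i=0\}$ when $i\le k$. In that case $\nabla w\in C^\alpha_*$, because the $r$-gradient of $w_j$ is $O(r_j^{\alpha-1})$ for $j\le k$ and is bounded for $j>k$. The spaces $C_*^{m,\alpha}$ and $C_*^{m,2+\alpha}$ require the same of all $x$-derivatives of order at most $m$.

Let $R_iw$ be the function obtained from $w$ by setting $x_i=0$. For $I\subset\{1,\dots,k\}$ put
\[
Z_Iw=\prod_{i\in I}(1-R_i)w .
\]
Then $Z_Iw$ vanishes on $\{x_i=0\}$ for $i\in I$, and $w-Z_Iw$ is a signed sum of restrictions of $w$. If $w\in C_*^{2+\alpha}$, then $R_iw\in C_*^{2+\alpha}$, and $A(R_iw)=A(w)$ on $\{x_i=0\}$.

Write $u=\sum_{i\le k}x_i\log x_i+V$, so that $V-v$ is analytic. The equations in $P$ and on the facets become
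\begin{equation}\label{local}
\det M(V)=h,\qquad \det M(R_iV)=R_ih,
\end{equation}
where $h/H$ is positive and analytic. Assume $H\in C_*^\alpha$. Since $D^2G$ is comparable to $\operatorname{diag}(1/X_j)$, Proposition \ref{whitney} and the interior estimates give
\begin{equation}\label{scaled}
\begin{gathered}
C^{-1}\Id\le M(V)\le C\,\Id,\ \text{ and $M(V)$ is bounded in $C^\alpha$}\\
\text{on each Whitney ball dilated to unit size.}
\end{gathered}
\end{equation}

We prove Theorem \ref{reg}(b) for $m=0$ by induction on $n$. The point $z$ is simple in each facet containing it, so we may assume $R_iV\in C_*^{2+\alpha}$. Normalize $y$ so that the Hessian of $V(0,y)$ at $0$ is $\Id$. For nonempty $I$, the matrix $M(V-Z_IV)$ is then in $C_*^\alpha$ and equals $\Id$ at $0$. Also $h(0)=1$.

\begin{lem}\label{liouville}
Suppose that $w\in C^2(\Omega)$ satisfies, in all of $\Omega$,
\[
|w|\le C\min_{i\le k}x_i,\qquad C^{-1}\Id\le\Id+A(w)\le C\,\Id,\qquad\det(\Id+A(w))=1 .
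\]
Then $A(w)=0$.
\end{lem}

\begin{proof}
Let $L=\sum a_{ij}A_{ij}$, with $a$ bounded and uniformly positive. The maximum principle holds for bounded subsolutions of $L$ on open subsets of $\Omega\cap\{x_1<T\}$. Indeed, for large $K$ the function $\sum_{i\le k}x_i+|y|^2+K\sqrt{x_1}$ is a positive strict supersolution there which tends to infinity.

Let $k\ge2$. We have $Lw=0$ for $a=\int_0^1(\Id+sA(w))^{-1}ds$. Let $\Psi=(x_1x_2)^{1/2+\delta}$ and $\xi=(x_1^{-1/2},-x_2^{-1/2},0,\dots,0)$. Then
\[
A(\Psi)=\Psi\big(-\tfrac14\xi\otimes\xi+O(\delta|\xi|^2)\big),
\]
so $L\Psi\le0$ for a small $\delta>0$. The inequality $|w|\le CT^{-2\delta}\Psi$ holds on the boundary of $\Omega\cap\{x_1+x_2<T\}$, hence inside. Letting $T\to\infty$ gives $w=0$.

Let $k=1$. By interior regularity $w$ is smooth. Each $y$-derivative $\zeta$ of $w$ solves $L\zeta=0$ with $a=(\Id+A(w))^{-1}$. Interpolating between $|w|\le Cx_1$ and $|D_y^2w|\le C$ gives $|\zeta|\le C\sqrt{x_1}$. Since $Lx_1^{3/4}\le0$, we get $|\zeta|\le CT^{-1/4}x_1^{3/4}$ for $x_1<T$. So $\zeta=0$ and $w=w(x_1)$, and the equation gives $w''=0$.
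\end{proof}

\begin{lem}\label{cont}
$M(V)(x)\to\Id$ as $x\to0$ in $\Omega$.
\end{lem}

\begin{proof}
Take a sequence $\bar x\to0$ in $\Omega$, and let $\lambda=\min_{i\le k}\bar x_i$. Along a subsequence each $\bar x_i/\lambda$, $i\le k$, converges in $[1,\infty]$. Let $I$ be the nonempty set of indices with finite limit. Introduce variables $s$ by
\[
x_i=\lambda s_i\quad(i\in I),\qquad x_j=\bar x_j+\sqrt{\lambda X_j(\bar x)}\;s_j\quad(j\notin I).
\]
The functions $Z_IV/\lambda$ are bounded by $C\min_{i\in I}s_i$, since $V$ is Lipschitz.

On compact subsets of $\R_+^I\times\R^{n-|I|}$ we have $X_j/X_j(\bar x)\to1$ for $j\notin I$, and $M(V-Z_IV)\to\Id$. By \eqref{scaled}, a subsequence of $Z_IV/\lambda$ converges there in $C^2$ to a function $w$. Moreover $M(V)\to\Id+A(w)$, with $A$ now taken in the variables $s$. The limit satisfies the hypotheses of Lemma \ref{liouville}, so $A(w)=0$. The points $\bar x$ converge in the variables $s$ to an interior point, and the lemma follows.
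\end{proof}

We now develop the linear theory. The next lemma is not restricted to a neighborhood of $0$.

\begin{lem}\label{step}
There is $C_1=C_1(n)$ such that for each $\theta\in(0,\frac18)$ there is $\ep>0$ with the following property. Let $x_0$ be any point of $\overline\Omega\cap\{x_1=0\}$, and let
\[
L=\sum a_{ij}A_{ij}+\sum c_j\partial_{r_j},\qquad |a-\Id|+|c|\le\ep\ \text{ in }B_1=B_1(x_0).
\]
Suppose that $w\in C^0(\overline{B_1})\cap C^2(B_1\cap\Omega)$ satisfies $|w|\le1$ and $|Lw|\le\ep$, and that $|w|\le\ep$ on $B_1\cap\partial\Omega$. Then there is an affine function $\ell(x)$, independent of $x_1$, with
\[
|\ell|\le C_1\ \text{ on }B_1,\qquad|w-x_1\ell|\le C_1\theta^4\ \text{ on }B_\theta .
\]
\end{lem}

\begin{proof}
Let $\bar x\in B_{3/4}$ have $\bar x_i=0$, where $i\le k$. On $B_{1/4}(\bar x)$ compare $\pm w$ with
\[
\ep+C'\sum_j\frac{(x_j-\bar x_j)^2}{1+X_j(\bar x)}+C''r_i .
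\]
The sum is bounded below on the outer sphere, its image under $L$ is bounded, and $Lr_i\le-2$. So this is a barrier for suitable dimensional constants $C',C''$. It follows that $|w|\le\ep+C\min_{i\le k}r_i$ in $B_{1/2}$.

Suppose that the lemma fails along a sequence with $\ep\to0$. We may assume that each $r_i(x_0)$, $i\le k$, converges in $[0,\infty]$. Let $I\ni1$ be the set of indices with finite limit, and translate the remaining variables $r_j$ so that they vanish at $x_0$. By the Krylov--Safonov estimate and the boundary bound, a subsequence converges uniformly in $B_{1/2}$. The limit satisfies
\[
\sum_{i\in I}x_iw_{ii}+\sum_{j\notin I}\partial_{r_j}^2w=0,\qquad|w|\le C\min\Big(1,\min_{i\in I}r_i\Big).
\]

For $i\in I$ write $r_i=|z_i|$ with $z_i\in\R^4$. Then $W=w/\prod_{i\in I}x_i$ is harmonic off the subspaces $\{z_i=0\}$. It is locally integrable, and locally $\int_{|z_i|<\delta}|W|=O(\delta^3)$. A cutoff argument shows that $W$ is harmonic across these subspaces. Its $L^1$ norm on balls of radius $\frac14$ centered over $B_{1/4}$ is at most $C\prod_{i\in I}(1+r_i(x_0))^{-2}$.

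Interior estimates now show that $F=w/x_1$ is bounded in $C^2(B_{1/4})$, in the variables $r$, by a dimensional constant. It is even in each $r_i$ with $i\in I$, so $|\partial_{r_i}F(x_0)|\le C\min(1,r_i(x_0))$. Expand $F$ to first order at $x_0$. For $i\le k$ with $\bar r_i=r_i(x_0)>0$, use the identity
\[
r_i-\bar r_i=\frac{2(x_i-x_{0,i})}{\bar r_i}-\frac{(r_i-\bar r_i)^2}{2\bar r_i},
\]
taken along the sequence. This converts the Taylor polynomial into bounded affine functions $\ell(x)$, independent of $x_1$, for which $|w-x_1\ell|\le C\theta^4+o(1)$ on $B_\theta$. For $C_1>C$ this is a contradiction.
\end{proof}

For $0<\beta<2$, let $\mathcal P_\beta$ be the linear space of functions $w$ with the following property. For all $x_0\in\{x_1=0\}$ near $0$ and all small $\rho$, there is an affine function $\ell$, independent of $x_1$, such that
\[
|w-x_1\ell|\le C\rho^{2+\beta}\quad\text{on }B_\rho(x_0),
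\]
with $C$ independent of $x_0$ and $\rho$. We consider operators
\begin{equation}\label{L}
L=\sum a_{ij}A_{ij}+\sum c_jX_j\partial_j,\qquad a(x)\to\Id\text{ as }x\to0,\quad c\text{ bounded}.
\end{equation}

\begin{lem}\label{iter}
Let $L$ be as in \eqref{L}. If $\beta\ge1$, assume also that $c=0$ and that $|a_{1j}|\le Cx_1^{\beta/4}$ for $j\ne1$. Let $w$ be continuous, and $C^2$ in $\Omega$, with $|Lw|\le Cx_1^{\beta/2}$. Suppose that $w=g$ on $\partial\Omega$ for some $g\in\mathcal P_\beta$. Then $w\in\mathcal P_\beta$. The functions $\ell$ can be chosen so that, on $B_\rho(x_0)$,
\[
|\ell|\le C,\qquad|\nabla\ell|\le C\rho^{\beta-2},\qquad|L(x_1\ell)|\le C\rho^\beta,
\]
and also $\operatorname{osc}\ell\le C\rho^\beta$ if $\beta<1$.
\end{lem}

\begin{proof}
In the variables $x$, the ball $B_\rho(x_0)$ is comparable to a box with sides $\rho(\rho+r_j(x_0))$ for $j\le k$ and $\rho$ for $j>k$. So an affine function bounded by $1$ on it has $|\nabla\ell|\le C\rho^{-2}$ and $|\nabla_r\ell|\le C\rho^{-1}$ there.

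Let $\rho_m=(\theta/2)^m\rho_0$. The constants are chosen in this order: first $\theta$, then $\ep$ from Lemma \ref{step}, then $\rho_0$ and the neighborhood of $0$, and last a large $K$. Starting from $\ell_0=0$, we construct $\ell_m$ with
\begin{equation}\label{ind}
|w-x_1\ell_m|\le K\rho_m^{2+\beta},\qquad|\ell_{m+1}-\ell_m|\le CK\rho_m^\beta\qquad\text{on }B_{\rho_m}(x_0).
\end{equation}

Suppose that $\ell_m$ is given, and put $\rho=\rho_m$. Let $x_1\ell'$ approximate $g$ on $B_\rho$. Let $I$ be the set of $j\in\{2,\dots,k\}$ such that $\{x_j=0\}$ meets $B_{\rho/2}$. On the part of such a face where $x_1\ge c\rho^2$, within $B_\rho$, we have $|\ell'-\ell_m|\le CK\rho^\beta$. So the affine function $\ell''=(1-Z_I)(\ell'-\ell_m)$ is bounded by $CK\rho^\beta$ on $B_\rho$. It agrees with $\ell'-\ell_m$ on these faces. With $\ell=\ell_m+\ell''$ we obtain
\[
|w-x_1\ell|\le C_2K\rho^{2+\beta}\ \text{ on }B_\rho,\qquad|w-x_1\ell|\le C\rho^{2+\beta}\ \text{ on }B_{\rho/2}\cap\partial\Omega .
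\]
Here $C_2=C_2(n)$, and the last constant is independent of $K$.

Summing the earlier increments gives, on $B_\rho$,
\[
|\ell|\le CK,\qquad|\nabla\ell|\le CK\rho^{\beta-2},\qquad \rho|\nabla_r\ell|\le CK\rho\sum_{i\le m}\rho_i^{\beta-1}.
\]
The last bound is at most $CK\rho^\beta$ if $\beta<1$, and at most $CK\rho|\log\rho|$ if $\beta\ge1$. Now
\[
L(x_1\ell)=2\sqrt{x_1}\sum_{j\ne1}a_{1j}\partial_{r_j}\ell+c_1x_1\ell+x_1\sum_jc_jX_j\partial_j\ell .
\]
If $\beta<1$, use that $a_{1j}\to0$. If $\beta\geq1$, use that $\rho^{1+\beta/2}|\log\rho|=o(\rho^\beta)$. In both cases $|L(x_1\ell)|\le\ep K\rho^\beta$ once $\rho_0$ and the neighborhood are small, independently of $K$. For large $K$ also $|Lw|\le\ep K\rho^\beta$.

Dilate the coordinates $r$ so that $B_{\rho/2}$ has unit radius. The first order coefficients become $O(\rho)$, and Lemma \ref{step} applies to $(w-x_1\ell)/(C_2K\rho^{2+\beta})$. It gives $\ell_{m+1}$ with
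\[
|w-x_1\ell_{m+1}|\le C_1C_2\theta^4K\rho^{2+\beta}\quad\text{on }B_{\rho_{m+1}}.
\]
This proves \eqref{ind} if $C_1C_2\theta^4\le(\theta/2)^{2+\beta}$, which holds for small $\theta$ because $\beta<2$. The stated bounds on $\ell$ were obtained along the way.
\end{proof}

\begin{prop}\label{schauder}
Let $L$ be as in \eqref{L}, with coefficients bounded in $C^\alpha$ on Whitney balls dilated to unit size. Let $Z$ be continuous, and $C^2$ in $\Omega$, with $LZ=f\in C_*^\alpha$. If $Z$ and $f$ vanish on $\partial\Omega$, then $Z\in C_*^{2+\alpha}$.
\end{prop}

\begin{proof}
Let $x\in\Omega$. After relabeling, $\rho=r_1(x)$ is the least of the $r_i(x)$, $i\le k$. Apply Lemma \ref{iter} with $\beta=\alpha$ and $g=0$, on $B_{2\rho}$ about the projection of $x$ to $\{x_1=0\}$. It gives a bounded constant $b$ with $|Z-bx_1|\le C\rho^{2+\alpha}$ on $B_{\rho/2}(x)$. On this ball $L(Z-bx_1)=f-bc_1x_1$ is $O(\rho^\alpha)$ and has bounded $C_*^\alpha$ seminorm. The interior Schauder estimate gives $|A(Z)|\le C\rho^\alpha$ and a uniform bound for the $C^\alpha_*$ seminorm of $A(Z)$ on $B_{\rho/4}(x)$. Hence $A(Z)$ is in $C_*^\alpha$ and vanishes on $\partial\Omega$.
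\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}(b) for $m=0$]
Let $Z=Z_{\{1,\dots,k\}}V$. Then
\[
\sum a_{ij}A_{ij}(Z)=\log h-\log\det M(V-Z),\qquad a=\int_0^1M(V-Z+sZ)^{-1}ds.
\]
The right-hand side of the equation is in $C_*^\alpha$, and it vanishes on $\partial\Omega$ by \eqref{local}. By \eqref{scaled} and Lemma \ref{cont}, Proposition \ref{schauder} applies. So $Z$, and with it $V$, belongs to $C_*^{2+\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}(a)]
We know that $V\in C_*^{2+\alpha}$. We show by induction on $n$ that $w=V-R_1V$ lies in $\mathcal P_{2\alpha}$, likewise for the other indices $i\le k$, and that $V\in C^{1,\alpha}$. By \eqref{local},
\[
Lw:=\sum a_{ij}A_{ij}(w)=\log h-\log R_1h=O(x_1^\alpha),\qquad a=\int_0^1M(R_1V+sw)^{-1}ds .
\]
For $j\ne1$, the entry $a_{1j}$ is in $C_*^\alpha$ and vanishes on $\{x_1=0\}$, so it is $O(x_1^{\alpha/2})$. On $\partial\Omega$ we have $w=g:=(1-Z_{\{2,\dots,k\}})w$. This is a signed sum of restrictions of $w$ to proper faces, so $g\in\mathcal P_{2\alpha}$ by induction. Lemma \ref{iter} gives $w\in\mathcal P_{2\alpha}$.

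Let $x\in\Omega$, with $x_1$ the least of $x_1,\dots,x_k$, and let $\rho=r_1(x)$. On $B_{\rho/2}(x)$ we can write $w=x_1\ell+\zeta$, where
\[
|\zeta|\le C\rho^{2+2\alpha},\qquad|L\zeta|\le C\rho^{2\alpha},\qquad|\nabla\ell|\le Cx_1^{\alpha-1}.
\]
Interior $W^{2,p}$ estimates bound $\zeta/\rho^{2+2\alpha}$ in $C^{1,\alpha}$ on $B_{\rho/4}(x)$ dilated to unit size.

Consider the Euclidean ball of radius $cx_1$ about $x$. There $\partial_j=X_j^{-1/2}\partial_{r_j}$ with $X_j^{-1/2}\le C/\rho$. Dilated distances are at most $C\rho^{-2}$ times Euclidean ones. So on this ball the Euclidean $C^\alpha$ seminorm of $\nabla\zeta$ is at most $C\rho^{-1}\rho^{1+2\alpha}\rho^{-2\alpha}=C$. That of $\nabla(x_1\ell)$ is at most $C|\nabla\ell|x_1^{1-\alpha}\le C$. That of $\nabla R_1V$ is bounded by induction. Chaining these balls gives $\nabla V\in C^\alpha$.
\end{proof}

\section{Higher regularity and analyticity}

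From now on $a=M(V)^{-1}$. It lies in $C_*^\alpha$, it equals $\Id$ at $0$, and $a_{ij}=\delta_{ij}$ on $\{x_i=0\}$ for $i\le k$. Differentiating in $x_i$ creates a first order term, which we remove by adding dimensions. The reduction to interior regularity by a change of variables also appears in \cite{HS}.

\begin{lem}\label{drift}
Let
\[
L=\sum a_{ij}A_{ij}+\sum_{i\le k}b_i\partial_i+\sum c_jX_j\partial_j,\qquad b_i,c_j\in C_*^\alpha .
\]
Suppose that $b_i\equiv0$ for $i$ in a set $I$, and that each other $b_i$ equals a positive integer $p_i$ on $\{x_i=0\}$. Let $w$ be continuous, and $C^2$ in $\Omega$, with $Lw=f\in C_*^\alpha$. Suppose that for every $i\in I$ we have $R_iw\in C_*^{2+\alpha}$, and $LR_iw=f$ on $\{x_i=0\}$. Then $w\in C_*^{2+\alpha}$.
\end{lem}

\begin{proof}
Put $Z=Z_Iw$. Then $w-Z\in C_*^{2+\alpha}$ and $LZ\in C_*^\alpha$. Both $Z$ and $LZ$ vanish on $\{x_i=0\}$ for $i\in I$.

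For $i\le k$ outside $I$, write $r_i=|z_i|$ with $z_i\in\R^{2p_i}$. On functions radial in $z_i$,
\[
a_{ii}A_{ii}+b_i\partial_i=\Delta_{z_i}+(a_{ii}-1)\partial_{r_i}^2+\frac{2(b_i-p_i)+1-a_{ii}}{2p_i-1}\big(\Delta_{z_i}-\partial_{r_i}^2\big).
\]
Also $x_i\partial_i=\frac12z_i\cdot\nabla_{z_i}$, and $A_{ij}=\partial_{r_i}\partial_{r_j}$ for $j\ne i$. Write $\partial_{r_i}=(z_i/|z_i|)\cdot\nabla_{z_i}$. Each discontinuous factor $z_i/|z_i|$ is multiplied by a H\"older function vanishing at $z_i=0$. So $L$ becomes an operator of the form \eqref{L} with H\"older coefficients, in which the $z_i$ count as $y$-variables.

The subspaces $\{z_i=0\}$ are removable. Indeed, near $0$ the function $\Psi=\sum_i(-\log|z_i|-|z_i|^{\alpha/2})$ is a positive supersolution off these subspaces, and it is infinite on them. On a small interior ball, solve the classical Dirichlet problem with right-hand side $LZ$ and boundary values $Z$. The solution differs from $Z$ by at most $\eta\Psi$ for every $\eta>0$, so it equals $Z$.

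Now Proposition \ref{schauder} applies in the new variables; if $I$ is empty, use the interior Schauder estimate instead. To return to the variables $x$, evaluate at $z_i=r_ie_1$. There $A_{ii}(Z)$ is the difference of the second derivatives in the directions $e_1$ and $e_2$ of $\R^{2p_i}$. The other $A_{ij}(Z)$ are mixed derivatives with one direction $e_1$. All are H\"older, and they vanish at $z_i=0$ by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}(b) for $m\ge1$]
By induction on $m$ and $n$, assume $V\in C_*^{m-1,2+\alpha}$ and $R_iV\in C_*^{m,2+\alpha}$. In particular, the derivatives of $V$ of order at most $m$ lie in $C^\alpha_*$. By classical theory $V$ is $C^{m+2}$ in $\Omega$. Note that $\sum a_{ij}A_{ij}=\sum u^{ij}\partial_i\partial_j$, where $(u^{ij})=(D^2u)^{-1}$.

Let $m=1$. For $t>k$ we have $\sum a_{ij}A_{ij}(V_t)=(\log h)_t$. For $t\le k$, put $p=V_t$. Differentiating the equation and using $p_j=u_{tj}-\delta_{tj}/x_t$, we find
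\[
\sum u^{ij}p_{ij}-\frac{u^{tt}}{x_t^2}+\frac1{x_t}=(\log h)_t,\qquad\sum u^{ij}p_ip_j=p_t-\frac1{x_t}+\frac{u^{tt}}{x_t^2}.
\]
Therefore $q=e^{-p}$ satisfies
\[
\sum a_{ij}A_{ij}(q)+q_t=-q\,(\log h)_t .
\]
For $i\ne t$, the same identities hold for $R_iV$ and $R_ih$, by \eqref{local}. These are the face conditions of Lemma \ref{drift}, which gives $V_t\in C_*^{2+\alpha}$.

Let $m\ge2$. Expand
\begin{equation}\label{expand}
\det M(V)=\sum_{S,\pi}\operatorname{sgn}(\pi)\prod_{j\in S}X_jV_{j\pi(j)},
\end{equation}
where $S$ runs over the index sets containing $\{k+1,\dots,n\}$ and $\pi$ over the permutations of $S$. Apply $\partial^\gamma$ with $|\gamma|=m$, and put $w=\partial^\gamma V$. Each resulting term is a constant times
\[
\prod_{j\in S\setminus T}X_j\ \prod_{j\in S}\partial^{\gamma^j}V_{j\pi(j)},\qquad|T|+\sum_j|\gamma^j|=m,
\]
where $T$ lists the factors $X_j$ that were differentiated. There are three cases.

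\emph{$T$ is empty.} The terms with some $|\gamma^j|=m$ add up to $h\sum a_{ij}A_{ij}(w)$. The others are products of entries of matrices $A(\partial^{\gamma^j}V)$ with $|\gamma^j|\le m-1$, so they lie in $C_*^\alpha$.

\emph{$T$ is nonempty and all $|\gamma^j|\le m-2$.} Every factor lies in $C_*^\alpha$.

\emph{$T=\{t\}$ and some $|\gamma^j|=m-1$.} The other factors are second derivatives of $V$, which lie in $C_*^\alpha$. If $t\notin\{j,\pi(j)\}$, the weight $\sqrt{X_jX_{\pi(j)}}$ is available and the term lies in $C_*^\alpha$. If $\{j,\pi(j)\}=\{t,l\}$ with $l\ne t$, the term is a $C_*^\alpha$ multiple of $X_l\partial_lw$. The terms with $j=\pi(j)=t$ add up to $h\gamma_ta_{tt}\partial_tw$.

After division by $h$ we have $Lw=f$ as in Lemma \ref{drift}, with $b_t=\gamma_ta_{tt}$. It remains to check the face conditions. Let $i\le k$ with $\gamma_i=0$. The terms with $i\in S$ retain the factor $x_i$, so their contributions to $f$ and to the coefficients of $c_lX_l\partial_l$ vanish on $\{x_i=0\}$. The terms with $i\notin S$ contain no $x_i$-derivative, and they restrict to the corresponding terms for $R_iV$. Hence \eqref{local} gives $LR_iw=f$ on $\{x_i=0\}$. By Lemma \ref{drift}, $w\in C_*^{2+\alpha}$.

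All points near $z$ are simple. So if $H$ is smooth near $z$, the result applies at each of them for every $m$, and $v$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}(c)]
We use Morrey's theorem \cite{M}: a smooth solution of a determined, real analytic, second order system is analytic wherever the principal symbol of the linearization is invertible.

By (b), $V$ is smooth. Put $x_i=|z_i|^2/4$ with $z_i\in\R^2$, for $i\le k$. Then $x_i\partial_i^2+\partial_i=\Delta_{z_i}$ and $x_i\partial_i=\frac12z_i\cdot\nabla_{z_i}$. For $I\subset\{1,\dots,k\}$ let $\partial^I=\prod_{i\in I}\partial_i$, and regard $V_I=\partial^IV$ as a smooth function of $(z,y)$. We show that the $2^k$ equations
\[
\partial^I\det M(V)=\partial^Ih
\]
form an analytic elliptic system for the $2^k$ functions $V_I$.

Apply the Leibniz rule to \eqref{expand}, keeping $x_jV_{jj}$ as a single factor when $\pi(j)=j\le k$. The factors receive derivatives $\partial^J$ for disjoint sets $J\subset I$. For the single factors,
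\[
\partial^J(x_jV_{jj})=\Delta_{z_j}V_J\quad(j\in J),\qquad\partial^J(x_jV_{jj})=\Delta_{z_j}V_J-V_{J\cup\{j\}}\quad(j\notin J).
\]
In every other factor $\partial^JV_{jl}$, treat each of the indices $j,l$ as follows. An index greater than $k$ is a $y$-derivative. An index $j\le k$ outside $J$ is adjoined to $J$. If $j\in J$, then $x_j$ has not been differentiated and is needed by no other factor, so we combine it with $\partial_j$ to form $\frac12z_j\cdot\nabla_{z_j}$.

The left-hand side of the $I$-th equation is now a polynomial in $z$, the unknowns, and their derivatives of order at most two. Second derivatives of $V_J$ occur only for $J\subset I$, so the principal symbol is triangular.

We compute its diagonal entry at the origin. Suppose that $\pi$ moves some $i\le k$. If $x_i$ was differentiated, no factor receives all of $\partial^I$, and the term has no second derivative of $V_I$. Otherwise the term contains $x_i$ or $z_i\cdot\nabla_{z_i}$, and contributes nothing at $z=0$. Undifferentiated factors $x_iV_{ii}$ also vanish there. Since $D_y^2V(0)=\Id$, what remains is $(\Delta_z+\Delta_y)V_I$. So the system is elliptic near the origin.

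By Morrey's theorem $V$ is analytic in $(z,y)$. Its restriction to $z_i=(r_i,0)$ is analytic and even in each $r_i$. It is therefore analytic in $x_i=r_i^2/4$ and $y$.
\end{proof}

\end{document}
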